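\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\CP}{\C\PP}
\newcommand{\SU}{{\operatorname{SU}}}
\newcommand{\vol}{{\operatorname{Vol}}}
\newcommand{\Sym}{{\operatorname{Sym}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\varepsilon}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\ucal}{\mathcal{U}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
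\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newenvironment{defin}{\medskip\noindent{\it Definition:\/} }{\medskip}

\title[Almost sure hyperbolicity of random zero sets]
{Almost sure hyperbolicity of random zero sets in the optimal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine the probability that the simultaneous zero set of $k$ random
$\SU(m+1)$ polynomials of degree $N$ is Kobayashi hyperbolic. Once $N$ exceeds
a constant depending only on $k$, this probability is $1$ if
$k(N+1)\ge 2m-1$ and $0$ otherwise, in every dimension $m>k$. In particular,
for all large $m$, almost every hypersurface of degree $N\ge 2m-2$ in $\CP^m$
is hyperbolic. In high dimensions this proves Kobayashi's conjecture on
hypersurfaces with the optimal degree bound, with ``generic'' understood in
the sense of measure.
\end{abstract}

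\maketitle

\section*{Introduction}

The subject of this paper is the holomorphic geometry of the simultaneous zero
set $Z_P\subset\CP^m$ of $k<m$ independent random polynomials
$P=(P_1,\dots,P_k)$ of degree $N$. The polynomials are drawn from the Gaussian
$\SU(m+1)$ ensemble, which is the basic example in the work of Bleher,
Shiffman and Zelditch \cite{BSZ} on random sections of positive line bundles.
They proved that the correlations of $Z_P$ at distances of order $N^{-1/2}$
have a universal limit, and they expected their probabilistic method to be of
use in geometry. Much has since been learned about the distribution of the
volume of random zero sets (e.g., \cite{SZZ,Gu}) and about the Riemannian
metrics they inherit (e.g., \cite{AG}). We ask a question about the complex
manifold $Z_P$ itself: what is the probability that it contains no {\it entire
curve\/}, that is, no nonconstant holomorphic image of $\C$? By Brody's
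theorem \cite{Br}, this is the probability that $Z_P$ is {\it hyperbolic\/} in
the sense of Kobayashi.

The question has a long history. Kobayashi \cite{Ko} conjectured in 1970 that
a generic hypersurface of high degree in $\CP^m$ is hyperbolic. The degree
must be at least $2m-2$, because every hypersurface of smaller degree contains
a line. The results of Clemens \cite{Cl}, Ein \cite{Ei} and Voisin \cite{Vo}
on algebraic subvarieties have led to the expectation that $2m-2$ is the true
bound, except in a few low dimensions (see the survey \cite{De}). For
transcendental curves the known bounds are far larger. Siu \cite{Si} and
Brotbek \cite{Bro} proved the conjecture in very high degree, and
B\'erczi and Kirwan \cite{BK} obtained a bound polynomial in $m$ (see also
\cite{Ca}). These proofs rest on jet differentials. Individual hyperbolic
hypersurfaces were constructed in all dimensions by Masuda and Noguchi
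\cite{MN}, and with degree quadratic in $m$ by Siu and Yeung \cite{SY},
Shiffman and Zaidenberg \cite{SZa} and Huynh \cite{Hu}, the last in degree
about $m^2/4$. We know of no earlier examples whose degree is $o(m^2)$.

Our main result (Theorem \ref{main}) says that, almost surely, lines are the
only obstruction to hyperbolicity:

\bigskip
\begin{quote}{\it For each $k\ge1$ there is a number $N_0(k)$ such that for
all $m>k$ and all $N\ge N_0(k)$,
$$\operatorname{Prob}\{Z_P \text{ is hyperbolic}\}=
\begin{cases}1&\text{if } k(N+1)\ge 2m-1,\\
0&\text{if } k(N+1)\le 2m-2.\end{cases}$$}\end{quote}

\bigskip
Since $N_0(k)$ does not depend on the dimension, the case $k=1$ gives the
expected bound in Kobayashi's conjecture (Corollary \ref{hyp}):

\bigskip
\begin{quote}{\it For all sufficiently large $m$ and every $N\ge 2m-2$, the
smooth hyperbolic hypersurfaces of degree $N$ in $\CP^m$ form an open dense
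set of full measure.}\end{quote}

\bigskip
We should state the limits of these results. The exceptional set is shown to
be closed and of measure zero, but it is not shown to lie in a proper
algebraic subvariety, as it does in the higher degrees of \cite{Si,Bro,BK}.
The constant that we obtain, $N_0(k)=10^{27}k^7$, has not been optimized, and
nothing new follows in low dimensions. The companion conjecture on complements
of hypersurfaces is not treated.

To describe the proof, we recall why a very general $Z_P$ of high degree has
no rational curves. Rational curves come in countably many algebraic families.
If every $Z_P$ contained one, then some curve would move along with $P$ in all
directions, and Clemens showed that its normal bundle is too negative for
this. Debarre, Pacienza and P\u aun \cite{DPP} extended the second half of the
argument to entire curves. The first half has no evident analogue, since
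entire curves depend on infinitely many parameters. Every $Z_P$ might contain
one, and yet none of them might move with $P$.

We replace the first half by a volume estimate. An entire curve gives
holomorphic discs $F$ in the cone over $Z_P$ whose Nevanlinna characteristic
$t$, which we call the {\it depth\/}, tends to infinity. A disc follows a
variation $Q$ of $P$ to first order if the equation $Q(F)+dP_F(G)=0$ has a
holomorphic solution $G$. On a disc this equation can always be solved, so the
issue is the size of $G$. We prove (Theorem \ref{flex}):

\bigskip
\begin{quote}{\it For almost every $P$ such that $Z_P$ is not hyperbolic,
there are discs of arbitrarily large depth $t$, exponentially close to $Z_P$,
with the following property. For all $Q$ in a subspace of codimension at most
$kN^{4/3}$, the linearized equation has an exponentially accurate solution of
size at most $e^{t/50}\|Q\|$.}\end{quote}

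\bigskip
As in the derivation of the zero correlation formula of \cite{BSZ}, we
integrate over the fibers of an incidence variety. Here its points are pairs
consisting of a system $P$ and a jet of a disc, and the order of the jet tends
to infinity with $t$. The estimate is a quantitative Sard theorem in the
spirit of Yomdin \cite{Yo}, and it follows from the inequalities of Lelong and
B\'ezout.

The other half of the proof is deterministic (Theorem \ref{rigid}):

\bigskip
\begin{quote}{\it If $k(N+1)\ge 2m-1$ and $Z_P$ is a smooth complete
intersection containing no algebraic curve of degree at most $\sqrt N/3$,
then no such discs exist.}\end{quote}

\bigskip
This is a form of Clemens' obstruction that survives the loss of $kN^{4/3}$
directions. We make up for the missing directions by adding $k$ auxiliary
unknowns of degree about $N/100$ to the linearized equation. Their cost is
covered by a lower bound for the degree of a scroll containing a curve of
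$Z_P$ (Lemma \ref{scroll}). The proof of that bound uses an idea of Voisin
\cite{Vo} and of Clemens and Ran \cite{CR}: when certain multiplication maps
all have rank at most one, they single out a line through each point.

Heuristically, the argument is a competition between entropy and energy. A
given disc of depth $t$ is obstructed in about $N^{4/3}$ directions, so it
persists only on a set of systems of measure $e^{-cN^{4/3}t}$. By B\'ezout's
theorem, the number of essentially different discs is at most
$e^{C(N\log N)t}$. Both exponents are linear in $t$, and the first one wins
when $N$ is large. Letting $t\to\infty$ then gives probability zero at a fixed
degree $N$.

\bigskip
\section{Notation}\label{notation}

In this section we describe the ensemble, state the classical results that we
use, and fix some constants.

\subsection{$\SU(m+1)$ polynomials}
Let $V=\C^{m+1}$, with its standard norm and the bilinear product
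$x\cdot y=\sum x_iy_i$. We write $\pcal_j$ for the space of homogeneous
polynomials of degree $j$ on $V$, with the Hermitian norm
$$\Big\|\sum_{|J|=j}c_J\sqrt{j!/J!}\;x^J\Big\|^2=\sum|c_J|^2\,.$$
Evaluation at $x\in V$ is a functional of norm $|x|^j$ on $\pcal_j$.

Let $1\le k<m$. The ensemble of $k$ independent $\SU(m+1)$ polynomials of
degree $N$ is the space $\scal=\pcal_N^k$ with its standard Gaussian measure.
This measure has the same null sets as Lebesgue measure. We regard a system
$P\in\scal$ as a map $V\to\C^k$, with zero set $Z_P\subset\CP^m$. We call $P$
{\it regular\/} if $dP_x:V\to\C^k$ is surjective whenever $x\ne0$ and
$P(x)=0$. By Bertini's theorem, the regular systems form a nonempty Zariski
open set.

\subsection{Classical results}\label{classical}
We write $\D$ for the open unit disc in $\C$ and $\D_r$ for the disc of radius
$r$ about $0$.

\smallskip\noindent{\it Brody's theorems\/} \cite{Br}. A compact complex
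manifold is hyperbolic if and only if it contains no entire curve. If it is
not hyperbolic, it contains an entire curve with bounded derivative. In a
smooth family of compact complex manifolds, hyperbolicity is an open condition
for the classical topology.

\smallskip\noindent{\it Lelong's inequalities\/} (see \cite{Ch}). Let $A$ be
an affine algebraic variety of pure dimension $a$, and let $B(X,r)$ be a
Euclidean ball in the ambient space. Then
\begin{equation}\label{lelong}
\vol_{2a}\big(A\cap B(X,r)\big)\le \deg A\;\frac{\pi^a}{a!}r^{2a}\,,\qquad
\vol_{2a}\big(A\cap B(X,r)\big)\ge\frac{\pi^a}{a!}r^{2a}\ \text{ if } X\in A\,.
\end{equation}

\smallskip\noindent{\it B\'ezout's inequality\/} \cite[Example 8.3.1]{Fu}. The
degrees of the irreducible components of the common zero set of polynomials of
degrees at most $d_1,\dots,d_s$, where $d_i\ge1$, have sum at most
$d_1\cdots d_s$.

\smallskip\noindent{\it The corona theorem with bounds\/} (see \cite{Ro},
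\cite[Ch.~VIII]{Ga}). If $F:\D\to V$ is holomorphic and $0<\delta\le|F|\le1$,
then there is a holomorphic $H:\D\to V$ with $F\cdot H=1$ and
$|H|\le C_m\delta^{-4}$.

\smallskip\noindent{\it Kleiman's theorem\/} (see \cite[\S1.4]{La}). A rational
divisor class on a projective manifold is {\it nef\/} if it has nonnegative
degree on every curve. The sum of a nef class and an ample class is ample.

\subsection{Constants}
Throughout the paper we assume that
\begin{equation}\label{N0} N\ge N_0(k)=10^{27}k^7\,,\end{equation}
and we put $b=\lfloor N/100\rfloor$. We use (\ref{N0}) only through the
inequalities
\begin{equation}\label{large}
N>600,\qquad \frac b2\ge\frac{\sqrt N}3\,,\qquad
\frac{b\sqrt N}{6}>N^{4/3}\ge 10^7k^2N\log N\,.
\end{equation}
We also fix
$$\rho=e^{-1/4000},\qquad \ell=8000,\qquad
\zeta_j=\rho^2e^{2\pi ij/\ell}\quad(1\le j\le \ell)\,,$$
and we write $\langle u\rangle$ for the mean of a function $u$ over the circle
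$|z|=\rho$. In all asymptotic statements, $m,k,N$ are fixed and the parameter
$t$ tends to infinity.

\bigskip
\section{Deformation of discs}\label{deformation}

This section contains the probabilistic half of the proof. We first give a
general estimate for incidence varieties whose fibers have very large
dimension. We then extract deep discs from an entire curve, describe their
jets by polynomial equations, and apply the estimate (Theorem \ref{flex}). No
relation between $m$ and $N$ is assumed here.

\subsection{General estimate for incidence varieties}
The following lemma says that, for most values of a parameter, a system of
equations that has a bounded solution also has a solution of moderate size
that does not move too fast with the parameter. The important feature is that
the number $D$ of unknowns enters only polynomially.

\begin{lem}\label{sard}
Let $J\subset\C^p\times\C^D$ be the zero set of a polynomial map $E$ whose
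components have degrees at most $d_1,\dots,d_s$, where $d_i\ge1$, and let
$\Delta=d_1\cdots d_s$. Given $r,K\ge1$, let $B$ be the set of $P\in\C^p$ with
$|P|\le r$ that have the following two properties:
\begin{itemize}
\item[(i)] $(P,X_0)\in J$ for some $X_0$ with $|X_0|\le r$;
\item[(ii)] if $(P,X)\in J$ and $|X|\le D+r$, then every linear map
$\Lambda:\C^p\to\C^D$ whose graph lies in $\ker dE_{(P,X)}$ satisfies
$\det(I+\Lambda^*\Lambda)>K$.
\end{itemize}
Then
$$\vol_{2p}(B)\le \pi^pe^{4r}(D+2r)^{2p}\,\frac{\Delta}{K}\,.$$
\end{lem}

\begin{proof}
The set $B$ is semialgebraic and hence measurable. The components of $J$ that
do not dominate $\C^p$ project to a null set. Let $A$ be a dominating
component, of dimension $p+a$ with $0\le a\le D$, and let $B_A$ be the set of
$P\in B$ for which (i) holds with $(P,X_0)\in A$. Let $A^\circ$ be the dense
Zariski open subset of $A$ on which $A$ is smooth and the projection to $\C^p$
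is a submersion. For almost every $P$, the fiber $A_P$ has pure dimension $a$,
and $A_P\setminus A^\circ_P$ has smaller dimension.

At a point of $A^\circ$, the orthogonal complement of the tangent space of the
fiber in the tangent space of $A$ is the graph of a linear map
$\Lambda:\C^p\to\C^D$. This graph lies in $\ker dE$, and the real Jacobian of
its projection to $\C^p$ is $\det(I+\Lambda^*\Lambda)^{-1}$. By (ii), the
Jacobian is less than $1/K$ when $P\in B$ and $|X|\le D+r$. The coarea formula
and the first inequality of (\ref{lelong}) therefore give
$$\int_{B_A}\vol_{2a}\big(A_P\cap\{|X|\le D+r\}\big)\,dP
\le\frac{\deg A}{K}\,\frac{\pi^{p+a}}{(p+a)!}\,(D+2r)^{2p+2a}\,.$$
The ball $\{|X|\le D+r\}$ contains $B(X_0,D)$. By the second inequality of
(\ref{lelong}), the integrand is thus almost everywhere at least
$\pi^aD^{2a}/a!$. Since $(1+2r/D)^{2a}\le e^{4r}$, we obtain
$$\vol_{2p}(B_A)\le\pi^pe^{4r}(D+2r)^{2p}\,\frac{\deg A}{K}\,.$$
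We sum over $A$ and apply B\'ezout's inequality.
\end{proof}

\subsection{Deep discs}

\begin{defin}
A {\it disc of depth $t$\/} for the system $P$ is a holomorphic map
$F:\D\to V$ such that $P(F)=0$ and
\begin{equation}\label{deep}
e^{-6t}\le|F|\le1\,,\qquad |F(0)|\le e^{-t}\,,\qquad
\prod_{j=1}^{\ell}|F(\zeta_j)|\ge e^{-36t}\,.
\end{equation}
\end{defin}

Since $\ell=8000$, the last condition says that $\log|F|$ has, on average,
made almost all of its ascent from $-t$ to $0$ by the time it reaches the
circle $|z|=\rho^2$.

\begin{lem}\label{discs}
If $P$ is regular and $Z_P$ is not hyperbolic, then $P$ has discs of depth $t$
for infinitely many positive integers $t$.
\end{lem}

\begin{proof}
Take an entire curve in $Z_P$ with bounded derivative and lift it to a
holomorphic map $F_0:\C\to V\setminus\{0\}$. The Riesz measure $\mu$ of the
subharmonic function $\log|F_0|$ is nonzero and has bounded density. Put
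$$T(w,r)=\int\log^+\frac{r}{|z-w|}\,d\mu(z)\,,\qquad
\tau(r)=\sup_{w\in\C}T(w,r)\,.$$
Then $\tau(r)\to\infty$ and $\tau(r)=O(r^2)$, so there are arbitrarily large
$r$ with $\tau(2r)\le5\tau(r)$. For such an $r$, choose $w$ with
$T(w,r)\ge\tau(r)-1$ and let $t=\lfloor T(w,r)\rfloor$. If $r$ is large, then
$\tau(2r)\le5(t+2)\le6t$.

After an affine change of variable taking the disc $\{|z-w|<r\}$ to $\D$, we
have
\begin{equation}\label{potential}
\int_\D\log\frac1{|\zeta|}\,d\mu(\zeta)\ge t\,,\qquad
\int\log^+\frac{2}{|z-\zeta|}\,d\mu(\zeta)\le6t\quad\text{for all }z\,.
\end{equation}
In particular, $\mu(\D)\le 6t/\log2\le9t$. Let $h$ be a holomorphic function
on $\D$ whose real part has boundary values $\log|F_0|$, and let
$F=e^{-h}F_0$. Then $P(F)=0$ and
$$\log|F(z)|=-\int_\D\log\Big|\frac{1-\bar\zeta z}{z-\zeta}\Big|\,d\mu(\zeta)\,.$$
The first two conditions of (\ref{deep}) follow from (\ref{potential}). The
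mean of $\log|F|$ over $|z|=\rho^2$ equals
$$\int_\D\log\max(\rho^2,|\zeta|)\,d\mu(\zeta)\ \ge\ 9t\log\rho^2\ =\ -36t/\ell\,.$$
Hence the third condition holds after a suitable rotation of $\D$.
\end{proof}

\subsection{Flexible systems}
We can now say precisely what it means for deep discs to move with $P$.

\begin{defin}
A system $P\in\scal$ is {\it flexible\/} if, for some sequence $t\to\infty$,
there exist
\begin{itemize}
\item polynomial maps $F_t:\C\to V$ without zeros in $\overline\D_\rho$,
\item subspaces $W_t\subset\pcal_N$ of codimension at most $N^{4/3}$,
\item linear maps $Q\mapsto G_t(Q)$ from $W_t^k$ to the space of polynomial
maps $\C\to V$,
\end{itemize}
such that
\begin{equation}\label{fa}
\log|F_t(0)|\le-0.99\,t\,,\qquad \big\langle\log|F_t|\big\rangle\ge-0.01\,t\,,
\end{equation}
and such that on $\overline\D_\rho$ we have, for all $Q\in W_t^k$,
\begin{equation}\label{fb}
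|F_t|\le e^{0.02\,t}\,,\qquad |G_t(Q)|\le e^{0.02\,t}\|Q\|\,,
\end{equation}
\begin{equation}\label{fc}
|P(F_t)|\le e^{-t}|F_t|^N\,,\qquad
\big|Q(F_t)+dP_{F_t}\big(G_t(Q)\big)\big|\le e^{-t}|F_t|^N\|Q\|\,.
\end{equation}
\end{defin}

\begin{theo}\label{flex}
For almost every $P\in\scal$, either $Z_P$ is hyperbolic or $P$ is flexible.
\end{theo}

\begin{proof}
It suffices to consider regular systems with $\|P\|\le r$, for a fixed integer
$r\ge100$. Let $p=\dim\scal$.

\smallskip\noindent{\it Step 1: The incidence variety.\/}
For a positive integer $t$ we put $n=108000\,Nt$, so that
$$\rho^n=e^{-27Nt}\,.$$
The unknown is a tuple $X=(F,H,v,y_1,\dots,y_\ell)$, where $F,H:\C\to V$ are
polynomial maps of degree less than $n$ and $v,y_j\in V$. We use the Taylor
coefficients of $F$ and $H$ as orthonormal coordinates. Thus $X\in\C^D$ with
$D=(m+1)(2n+\ell+1)=O(t)$. Let $J_t\subset\scal\times\C^D$ be given by the
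equations
\begin{align}
P(F)&\equiv0\pmod{z^n}\,,\label{e1}\\
F\cdot H&\equiv e^{-25t}\pmod{z^n}\,,\label{e2}\\
F(0)&=e^{-t}v\,,\label{e3}\\
\textstyle\prod_{j=1}^\ell\big(y_j\cdot F(\zeta_j)\big)&=e^{-38t}\,.\label{e4}
\end{align}
In the variables $(P,X)$, these are $kn$ equations of degree $N+1$, $n$
quadratic equations, $m+1$ linear equations and one equation of degree
$2\ell$. The product of the degrees is $\Delta_t=(N+1)^{kn}\,2^n\cdot2\ell$.
We put $K_t=e^t\Delta_t$ and note that
\begin{equation}\label{entropy}
\log K_t\le 2\cdot10^5\,(kN\log N)\,t\,.
\end{equation}

Let $B_t\subset\scal$ be the set defined in Lemma \ref{sard} for $J_t$, $r$
and $K_t$. Its volume is $O(t^{2p}e^{-t})$, which is summable. By the
Borel--Cantelli lemma, almost every $P$ lies in only finitely many $B_t$. We
fix such a $P$, regular and with $\|P\|\le r$, and we assume that $Z_P$ is not
hyperbolic. We shall show that $P$ is flexible.

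\smallskip\noindent{\it Step 2: A bounded solution.\/}
Let $t$ be a large integer for which $P$ has a disc $F_*$ of depth $t$ (Lemma
\ref{discs}). By the corona theorem there is a holomorphic $H_*$ on $\D$ with
$F_*\cdot H_*=e^{-25t}$ and $|H_*|\le C_me^{-t}\le1$. Let $F,H$ be the Taylor
polynomials of $F_*,H_*$ of degree less than $n$. They satisfy (\ref{e1}) and
(\ref{e2}), and their coefficient vectors have norm at most $1$. By
(\ref{deep}), equation (\ref{e3}) holds with $|v|\le1$. Moreover,
$|F(\zeta_j)-F_*(\zeta_j)|=O(\rho^{2n})$ is less than $\frac12e^{-6t}$, so
$$\prod|F(\zeta_j)|\ge2^{-\ell}e^{-36t}\ge e^{-38t}\,.$$
Thus (\ref{e4}) can be solved with $|y_j|\le1$. We have found a point
$(P,X_0)\in J_t$ with $|X_0|^2\le\ell+3\le r^2$.

Since $P\notin B_t$, property (ii) of Lemma \ref{sard} fails. Hence there are
a point $(P,X)\in J_t$ with $|X|\le D+r$ and a linear map
$\Lambda:\scal\to\C^D$ whose graph satisfies the linearization of
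(\ref{e1})--(\ref{e4}) at $(P,X)$, such that
\begin{equation}\label{det}\det(I+\Lambda^*\Lambda)\le K_t\,.\end{equation}
From now on, $F,H,v,y_j$ denote the components of this new point $X$, and we
set $F_t=F$.

\smallskip\noindent{\it Step 3: The new disc is still deep.\/}
Let $\Gamma=\sqrt n\,(D+r)=O(t^{3/2})$. Then $|F|,|H|\le\Gamma$ on
$\overline\D$, and $|v|,|y_j|\le\Gamma$. For large $t$, this gives the first
inequality of (\ref{fb}) and, by (\ref{e3}), the first inequality of
(\ref{fa}). By (\ref{e1}), (\ref{e2}) and the Schwarz lemma,
$$|P(F)|\le r\Gamma^Ne^{-27Nt}\,,\qquad
|F\cdot H-e^{-25t}|\le(\Gamma^2+1)e^{-27Nt}\qquad\text{on }\overline\D_\rho\,.$$
The second estimate shows that
\begin{equation}\label{lower}
|F|\ge \frac{e^{-25t}}{2\Gamma}\ge e^{-26t}\qquad\text{on }\overline\D_\rho\,,
\end{equation}
and the first inequality of (\ref{fc}) follows.

Next, the function $u=\log(|F|/\Gamma)$ is subharmonic and nonpositive on
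$\D$. The average of the Poisson kernels of $\D_\rho$ at the points
$\zeta_1,\dots,\zeta_\ell$, evaluated at $\rho e^{i\theta}$, equals
$$\sum_{s\in\mathbb Z}\rho^{\ell|s|}e^{i\ell s\theta}\ \ge\
1-\frac2{e^2-1}\ >\ \frac12\,.$$
Therefore, by (\ref{e4}),
$$\frac12\langle u\rangle\ \ge\ \frac1\ell\sum_{j=1}^\ell u(\zeta_j)\ \ge\
-\frac{38t}{8000}-2\log\Gamma\,.$$
Thus $\langle\log|F|\rangle\ge-0.0095\,t-3\log\Gamma$, which gives the second
inequality of (\ref{fa}).

\smallskip\noindent{\it Step 4: The variations.\/}
Each singular value of $\Lambda$ that exceeds $e^{0.01t}$ contributes more
than $t/50$ to $\log\det(I+\Lambda^*\Lambda)$. By (\ref{entropy}) and
(\ref{det}), there are at most $10^7kN\log N$ such singular values. Hence
$|\Lambda Q|\le e^{0.01t}\|Q\|$ on a subspace $W'\subset\pcal_N^k$ of at most
this codimension. Let $W_t$ be the space of polynomials in $\pcal_N$ whose
images under all $k$ coordinate inclusions $\pcal_N\to\pcal_N^k$ lie in $W'$.
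Then $W_t^k\subset W'$, and by (\ref{large}) the codimension of $W_t$ is at
most $10^7k^2N\log N\le N^{4/3}$.

For $Q\in W_t^k$, let $G_t(Q)$ be the $F$-component of $\Lambda Q$. On
$\overline\D$ we have $|G_t(Q)|\le\sqrt n\,e^{0.01t}\|Q\|$, which gives the
second inequality of (\ref{fb}). The linearization of (\ref{e1}) reads
$$Q(F)+dP_F\big(G_t(Q)\big)\equiv0\pmod{z^n}\,.$$
The left side is at most $(\Gamma^N+Nr\Gamma^{N-1}e^{0.02t})\|Q\|$ on
$\overline\D$. On $\overline\D_\rho$ the Schwarz lemma improves this bound by
the factor $e^{-27Nt}$. Together with (\ref{lower}), this yields the second
inequality of (\ref{fc}).
\end{proof}

\begin{rem}
The point $X$ supplied by Lemma \ref{sard} may be far from $X_0$. The unknowns
$H,v,y_j$ are there to express the conditions (\ref{deep}) as upper bounds,
in such a way that a loss of a power of $t$ does no harm.
\end{rem}

\bigskip
\section{Curves and scrolls}\label{curves}

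We now turn to the algebraic curves on $Z_P$. Our aim is to show that a
certain line bundle on a Grassmann bundle over $Z_P$ is ample (Theorem
\ref{ample}). Throughout this section we assume that
\begin{equation}\label{threshold} k(N+1)\ge 2m-1\,.\end{equation}
This implies that
\begin{equation}\label{mbound} m+1\le k\,(N/2+2)\,.\end{equation}

\subsection{Curves of low degree}

\begin{defin}
A system $P$ is {\it admissible\/} if it is regular and $Z_P$ contains no
algebraic curve of degree at most $\sqrt N/3$.
\end{defin}

\begin{lem}\label{low}
{\rm(a)} The admissible systems contain a nonempty Zariski open subset of
$\scal$.

{\rm(b)} Let $P$ be admissible, let $C\subset Z_P$ be an irreducible curve,
and let $I\subset\pcal_b$ be a subspace of codimension at most $N^{4/3}$. Then
some element of $I$ does not vanish identically on $C$.
\end{lem}

\begin{proof}
(a) Consider the irreducible curves of degree $e\le\sqrt N/3$ whose linear
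span has dimension $r$. Two distinct curves of this kind meet in at most $e^2$
points, so such a curve is determined by any $e^2+1$ of its points. Those in a
given $r$-plane therefore form a family of dimension at most $(r-1)(e^2+1)$,
and the whole family has dimension at most
$$\delta_r=(r+1)(m-r)+(r-1)(e^2+1)\,.$$
At a smooth point of such a curve, the linear forms have $r+1$ different
finite orders of vanishing along the curve. The sums of $N$ of these orders
take at least $Nr+1$ values, so the curve imposes at least $k(Nr+1)$ linear
conditions on $P$. It remains to check that $\delta_r<k(Nr+1)$. For $r=1$ this
is (\ref{threshold}). For $r\ge2$ we have
$$\delta_r\le\frac{3r}2\cdot\frac{k(N+1)}2+r\Big(\frac N9+1\Big)
\le rk\Big(\frac{31N}{36}+\frac74\Big)<rkN\,.$$

(b) A general linear projection maps $C$ birationally onto a plane curve of
the same degree $e>\sqrt N/3$. Hence the number of conditions that $C$ imposes
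on $\pcal_b$ is at least
$$\sum_{i=0}^b\min(i+1,e)\ \ge\ \frac b2\cdot\frac{\sqrt N}3\ >\ N^{4/3}\,,$$
by (\ref{large}).
\end{proof}

\subsection{The degree of a scroll}
In geometric terms, the next lemma bounds from below the degree of a family of
$q$-planes passing through the points of the $j$-th Veronese image of a curve
of $Z_P$.

\begin{lem}\label{scroll}
Suppose that $Z_P$ contains no line. Let $\nu:C\to Z_P$ be a nonconstant map
from a smooth connected projective curve, and let $\lcal=\nu^*\ocal(1)$ have
degree $e$. Let $j\ge1$, and suppose that the evaluation map
$\pcal_j\otimes\ocal_C\to\lcal^j$ factors through a quotient bundle $\ecal$ of
$\pcal_j\otimes\ocal_C$ of rank $q+1$. Then
$$\deg\ecal\ge\Big(j-\frac q2-\frac N8\Big)e\,.$$
\end{lem}

\begin{proof}
Let $\mcal_j$ be the kernel of $\pcal_j\otimes\ocal_C\to\lcal^j$. The kernel
of $\ecal\to\lcal^j$ is a quotient bundle of $\mcal_j$ of rank $q$. So it
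suffices to show that every quotient bundle $\kcal$ of $\mcal_j$ of rank $q$
satisfies
\begin{equation}\label{K}
\deg\kcal\ge-\Big(\frac q2+\frac N8\Big)e\,.
\end{equation}
We use induction on $q$, the case $q=0$ being trivial.

The bundle $\mcal_1$ has degree $-e$. Its subsheaves have nonpositive degree,
since they lie in a trivial bundle. Hence every quotient of $\mcal_1$ has
degree at least $-e$. For $R\in\pcal_{j-1}$, let $\beta_R:\mcal_1\to\kcal$ be
multiplication by $R$ followed by the projection $\mcal_j\to\kcal$. The ideal
of a point of $\CP^m$ is generated by linear forms, so the images of the
$\beta_R$ span every fiber of $\kcal$. If $q=1$, some $\beta_R$ is nonzero, so
$\deg\kcal\ge-e$ and (\ref{K}) holds. We now let $q\ge2$.

Suppose first that some $\beta_R$ has generic rank $q'\ge2$. The saturation
$\fcal\subset\kcal$ of its image has degree at least $-e\ge-q'e/2$. The
inductive hypothesis for $\kcal/\fcal$ then gives (\ref{K}).

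Suppose next that every $\beta_R$ has rank at most one at every point. If a
vector space of linear maps of rank at most one has images spanning a space of
dimension at least two, then its nonzero members all have the same kernel.
Hence $\ncal=\bigcap_R\ker\beta_R$ is a subbundle of $\mcal_1$ of corank one.
We put
$$\ucal=(\pcal_1\otimes\ocal_C)/\ncal\,,\qquad \acal=\mcal_1/\ncal\,,\qquad
s=\deg\ucal\,.$$
Then $\ucal$ is globally generated of rank two, and $\acal$ is a line bundle
of degree $s-e$. For $y\in C$, the linear forms in $\ncal_y$ cut out a line
through $\nu(y)$. The forms of degree $i$ on this line make up
$\Sym^i\ucal_y$, and those vanishing at $\nu(y)$ make up
$\acal_y\otimes\Sym^{i-1}\ucal_y$.

None of these lines lies in $Z_P$. So one of $P_1,\dots,P_k$ restricts to a
nonzero section of
$$\acal\otimes\Sym^{N-1}\ucal\ \cong\
\operatorname{Hom}\big(\Sym^{N-1}\ucal,\ \acal\otimes(\det\ucal)^{N-1}\big)\,.$$
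Since $\Sym^{N-1}\ucal$ is globally generated, the line bundle
$\acal\otimes(\det\ucal)^{N-1}$ has a nonzero section. Its degree is $Ns-e$,
and therefore
\begin{equation}\label{s} s\ge e/N\,.\end{equation}

The map $\mcal_j\to\kcal$ vanishes on $\ncal\cdot\pcal_{j-1}$, so $\kcal$ is a
quotient of $\acal\otimes\Sym^{j-1}\ucal$. We now use the classical
isomorphism
$$\textstyle\bigwedge^q\Sym^{j-1}\ucal\ \cong\
(\det\ucal)^{q(q-1)/2}\otimes\Sym^q\big(\Sym^{j-q}\ucal\big)\,.$$
(It expresses the fact that an alternating polynomial in $q$ vectors
$\eta_1,\dots,\eta_q$ of a plane is the product of
$\prod_{i<i'}\eta_i\wedge\eta_{i'}$ and a symmetric polynomial.) The last
factor is globally generated, and $\det(\kcal\otimes\acal^{-1})$ is a quotient
of the left side. Using (\ref{s}), we obtain
$$\deg\kcal\ \ge\ q(s-e)+\frac{q(q-1)}2\,s\ \ge\
\Big(\frac{q^2}{2N}-q\Big)e\ =\
\Big(\frac{(2q-N)^2}{8N}-\frac q2-\frac N8\Big)e\,.$$
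This proves (\ref{K}).
\end{proof}

\subsection{Incomplete linear systems}\label{incomplete}
Lemma \ref{scroll} concerns the space of all polynomials of a given degree,
whereas Theorem \ref{flex} provides only a subspace. We bridge the gap by a
standard argument about maps of maximal rank.

\begin{lem}\label{rank}
Let $W\subset\pcal_N$ be a subspace of codimension $c$. Then there are a
polynomial $R\in\pcal_{N-b}$ and a subspace $I\subset\pcal_b$ of codimension
at most $c$ such that
$$I\cdot\pcal_{N-b}\subset W+R\,\pcal_b\,.$$
\end{lem}

\begin{proof}
For $R\in\pcal_{N-b}$, let $\alpha_R:\pcal_b\to\pcal_N/W$ be multiplication by
$R$. Choose $R$ so that $\alpha_R$ has the largest possible rank, and let
$I=\ker\alpha_R$. Let $g\in I$ and $R'\in\pcal_{N-b}$. If $\alpha_{R'}(g)$ were
not in the image of $\alpha_R$, then $\alpha_R+\ep\alpha_{R'}$ would have
larger rank than $\alpha_R$ for small $\ep\neq0$. Hence
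$gR'\in W+R\,\pcal_b$.
\end{proof}

Now let $P$ be admissible, let $W\subset\pcal_N$ have codimension at most
$N^{4/3}$, and choose $R$ and $I$ as in Lemma \ref{rank}. We form the vector
space
$$\wh W=\End(V)\oplus\pcal_b^k\oplus W^k\,,$$
and for $x\in V$ we define a linear map $\ep_x:\wh W\to\C^k$ by
\begin{equation}\label{eps}
\ep_x(\xi,g,Q)=dP_x(\xi x)+R(x)\,g(x)+Q(x)\,.
\end{equation}
It is homogeneous of degree $N$ in $x$. It is surjective when $[x]\in Z_P$,
because $P$ is regular. Let $\G$ be the Grassmannian of subspaces
$T\subset\wh W^*$ of dimension $m+1+k$, and let
$$\Sigma=\big\{([x],T)\in Z_P\times\G:\ \text{the $k$ components of $\ep_x$
lie in }T\big\}\,.$$
This is a Grassmann bundle over $Z_P$, and so it is a compact complex
submanifold of $\CP^m\times\G$. We write $h$ for the hyperplane class of
$\CP^m$ and $\sigma$ for the Pl\"ucker class of $\G$.

\begin{theo}\label{ample}
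Let $\gamma=m+1+11kb$. Then $\sigma-\gamma h$ is ample on $\Sigma$.
\end{theo}

\begin{proof}
We first show that $\sigma-\gamma_0h$ is nef on $\Sigma$, where
$$\gamma_0=k\Big(\frac{7N}8-b\Big)-\frac{m+1}2\,.$$
Let $C\to\Sigma$ be a map from a smooth connected projective curve, and let
$\nu:C\to Z_P$ be its projection. If $\nu$ is constant, there is nothing to
prove. Otherwise let $\lcal=\nu^*\ocal(1)$, of degree $e$, and let $\tcal$ be
the pull-back to $C$ of the dual of the tautological bundle of $\G$. We must
show that $\deg\tcal\ge\gamma_0e$. By the definition of $\Sigma$, the map
(\ref{eps}) factors as a composition of surjections
$$\wh W\otimes\ocal_C\longrightarrow\tcal\longrightarrow(\lcal^N)^{\oplus k}\,.$$

By Lemma \ref{low}(b), there is an $f\in I$ that does not vanish identically
on $\nu(C)$. By Lemma \ref{rank}, there are linear maps
$\lambda_1,\dots,\lambda_k:\pcal_{N-b}\to\wh W$ such that, for
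$R'\in\pcal_{N-b}$, the vector $\ep_x(\lambda_iR')$ has $i$-th component
$f(x)R'(x)$ and all other components zero. Let $\tcal_i\subset\tcal$ be the
subsheaf generated by the images of $\lambda_1,\dots,\lambda_i$, with
$\tcal_0=0$, and let $\ecal_i$ be the quotient of $\tcal_i/\tcal_{i-1}$ by its
torsion. Then $\ecal_i$ is a quotient bundle of $\pcal_{N-b}\otimes\ocal_C$.

The $i$-th component $\tcal\to\lcal^N$ vanishes on $\tcal_{i-1}$ and maps
$\tcal_i$ onto $f\cdot\lcal^{N-b}$. Dividing by $f$, we see that the
evaluation map $\pcal_{N-b}\otimes\ocal_C\to\lcal^{N-b}$ factors through
$\ecal_i$. Let $q_i+1$ be the rank of $\ecal_i$. Since $\tcal$ has rank
$m+1+k$, we have $\sum q_i\le m+1$. Torsion sheaves have nonnegative degree,
and so does the globally generated sheaf $\tcal/\tcal_k$. Hence, by Lemma
\ref{scroll},
$$\deg\tcal\ \ge\ \sum_{i=1}^k\deg\ecal_i\ \ge\
\sum_{i=1}^k\Big(N-b-\frac{q_i}2-\frac N8\Big)e\ \ge\ \gamma_0e\,.$$

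Next, by (\ref{mbound}) and (\ref{large}),
$$\gamma_0-\gamma=k\Big(\frac{7N}8-12b\Big)-\frac32(m+1)\ \ge\
k\Big(\frac N{200}-3\Big)\ >\ 0\,.$$
Choose a rational number $\theta$ with $\gamma/\gamma_0<\theta<1$. Then
$$\sigma-\gamma h=\theta(\sigma-\gamma_0h)+
\big[(1-\theta)\sigma+(\theta\gamma_0-\gamma)h\big]$$
is the sum of a nef class and an ample class. It is ample by Kleiman's
theorem.
\end{proof}

\begin{rem}
The exact form of (\ref{threshold}) was needed only to exclude lines, in the
case $r=1$ of Lemma \ref{low}. All the other inequalities have a margin
proportional to $N$. This is why estimates as rough as those of
\S\ref{deformation} can lead to an exact threshold.
\end{rem}

\bigskip
\section{Rigidity and hyperbolicity}\label{hyperbolicity}

Theorem \ref{ample} was proved by examining algebraic curves, but it provides
a metric of positive curvature, and such a metric also controls holomorphic
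discs. We use it to rule out flexibility (Theorem \ref{rigid}). Together with
Theorem \ref{flex}, this gives the main result.

\subsection{Rigidity of deep discs}

\begin{theo}\label{rigid}
If $k(N+1)\ge2m-1$, then no admissible system is flexible.
\end{theo}

\begin{proof}
Suppose that $P$ is admissible and flexible, with data $F_t,W_t,G_t$. After
passing to a subsequence, the $W_t$ have constant dimension and converge to a
subspace $W\subset\pcal_N$ of codimension at most $N^{4/3}$. Choose linear
isometries $U_t:W^k\to W_t^k$ that converge to the inclusion of $W^k$ in
$\scal$. Let $R,\wh W,\G,\Sigma$ be associated with $P$ and $W$ as in
\S\ref{incomplete}. We give $\wh W$ the direct sum norm, using the
Hilbert--Schmidt norm on $\End(V)$.

\smallskip\noindent{\it Step 1: A positive metric near $\Sigma$.\/}
By Theorem \ref{ample}, the line bundle on $\CP^m\times\G$ with class
$\sigma-\gamma h$ has a positively curved metric over $\Sigma$. Extend it to a
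smooth metric over $\CP^m\times\G$ and multiply it by $e^{-A\chi}$, where
$\chi$ is a smooth function equal to the squared distance to $\Sigma$ near
$\Sigma$. Along $\Sigma$, the form $i\partial\bar\partial\chi$ is semipositive
with kernel $T\Sigma$. So for a large constant $A$, the curvature is positive
in all directions at the points of $\Sigma$, and hence on an open neighborhood
$\Omega$ of $\Sigma$.

Comparing this metric with the standard one, we obtain a smooth function
$\psi$ on $\CP^m\times\G$ with the following property. If a holomorphic map
from a plane domain into $\Omega$ is given by a nowhere zero holomorphic
vector $F$ and a nowhere zero holomorphic Pl\"ucker vector $\Theta$, then
\begin{equation}\label{sub}
\log|\Theta|-\gamma\log|F|+\psi([F],[\Theta])\quad\text{is subharmonic.}
\end{equation}
Neither $\Omega$ nor $\psi$ depends on $t$.

\smallskip\noindent{\it Step 2: Lifting the discs.\/}
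For $z\in\overline\D_\rho$ we define a linear map
$\Phi_t(z):\wh W\to V\oplus\C^k$ by
$$\Phi_t(z)(\xi,g,Q)=\Big(\xi F_t(z)-G_t(U_tQ)(z)\,,\ g\big(F_t(z)\big)\Big)\,.$$
Let $\Theta_t(z)\in\bigwedge^{m+1+k}\wh W^*$ be the exterior product of its
$m+1+k$ components. It is a polynomial in $z$, and
$|\Theta_t|^2=\det(\Phi_t\Phi_t^*)$. The summands $\End(V)$ and $\pcal_b^k$
alone show that $\Phi_t\Phi_t^*$ dominates the diagonal matrix with $m+1$
entries $|F_t|^2$ and $k$ entries $|F_t|^{2b}$. On the other hand, by
(\ref{fb}), each of the first $m+1$ components of $\Phi_t$ has norm at most
$2e^{0.02t}$, while each of the last $k$ has norm $|F_t|^b$. Therefore
\begin{equation}\label{theta}
|F_t|^{m+1+kb}\ \le\ |\Theta_t|\ \le\ \big(2e^{0.02t}\big)^{m+1}|F_t|^{kb}
\qquad\text{on }\overline\D_\rho\,.
\end{equation}
In particular, the components of $\Phi_t(z)$ span a subspace $T_t(z)\in\G$,
with Pl\"ucker vector $\Theta_t(z)$.

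We claim that for large $t$, the point $([F_t(z)],T_t(z))$ lies in $\Omega$
for all $z\in\overline\D_\rho$. Write $x=F_t(z)$, and let
$\ep':\wh W\to\C^k$ be the composition of $\Phi_t(z)$ with the map
$(v,w)\mapsto dP_x(v)+R(x)w$. The components of $\ep'$ lie in $T_t(z)$. By
(\ref{eps}),
$$(\ep_x-\ep')(\xi,g,Q)=(Q-U_tQ)(x)+
\Big[(U_tQ)(x)+dP_x\big(G_t(U_tQ)(z)\big)\Big]\,.$$
Hence (\ref{fc}) gives
$$\|\ep_x-\ep'\|=o(|x|^N)\,,\qquad |P(x)|=o(|x|^N)\,,$$
uniformly in $z$. Dividing by $|x|^N$ and using homogeneity, we see that every
limit point, as $t\to\infty$, of a sequence $([F_t(z_t)],T_t(z_t))$ with
$z_t\in\overline\D_\rho$ belongs to $\Sigma$. Since $\CP^m\times\G$ is
compact, the claim follows.

\smallskip\noindent{\it Step 3: The mean value inequality.\/}
Let $u_t=\log|\Theta_t|-\gamma\log|F_t|$. By (\ref{sub}) and the claim,
$$u_t(0)\le\langle u_t\rangle+2\sup|\psi|\,.$$
Recall that $\gamma=m+1+11kb$. The two sides of (\ref{theta}), combined with
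(\ref{fa}), give
\begin{align*}
u_t(0)&\ \ge\ -10kb\,\log|F_t(0)|\ \ge\ 9.9\,kb\,t\,,\\
\langle u_t\rangle&\ \le\ 0.02\,(m+1)\,t+0.01\,(m+1+10kb)\,t+O(1)\,.
\end{align*}
Letting $t\to\infty$ and using (\ref{mbound}), we conclude that
$$9.8\,kb\ \le\ 0.03\,(m+1)\ \le\ 0.03\,k\,(N/2+2)\,.$$
This is false, since $b>N/100-1$ and $N>600$.
\end{proof}

\subsection{The zero--one law}
We can now prove the results stated in the introduction.

\begin{theo}\label{main}
Let $1\le k<m$ and $N\ge10^{27}k^7$, and let $Z_P\subset\CP^m$ be the
simultaneous zero set of $k$ independent $\SU(m+1)$ polynomials of degree $N$.
\begin{itemize}
\item[(a)] If $k(N+1)\ge2m-1$, then $Z_P$ is almost surely a hyperbolic
manifold. The regular systems with hyperbolic zero set form an open dense
subset of $\scal$ of full measure.
\item[(b)] If $k(N+1)\le2m-2$, then $Z_P$ almost surely contains a line, and
so it is not hyperbolic.
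\end{itemize}
\end{theo}

\begin{proof}
(a) By Lemma \ref{low}(a), almost every $P$ is admissible. By Theorem
\ref{rigid}, such a $P$ is not flexible. Theorem \ref{flex} then shows that
$Z_P$ is hyperbolic for almost every $P$. The set in question is open by
Brody's theorem, and it is dense because it has full measure.

(b) This part is classical. For $N\ge3$, a general complete intersection of
$k$ hypersurfaces of degree $N$ in $\CP^m$ contains a line whenever the
expected dimension $2m-2-k(N+1)$ of its variety of lines is nonnegative
\cite[Th\'eor\`eme 2.1]{DM}.
\end{proof}

Taking $k=1$, we obtain:

\begin{cor}\label{hyp}
Let $m\ge2$ and $N\ge\max(2m-2,\,10^{27})$. Then the smooth hyperbolic
hypersurfaces of degree $N$ in $\CP^m$ form an open dense set of full measure.
In particular, for all sufficiently large $m$, the least degree of a
hyperbolic hypersurface in $\CP^m$ is exactly $2m-2$.
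\end{cor}

\subsection{Other line bundles}
For the Gaussian ensembles of \cite{BSZ} on a general manifold, we obtain
hyperbolic zero sets with positive probability. The bound on the degree is
universal, in that it involves only the dimension and the codimension.

\begin{cor}\label{general}
Let $L$ be a positive and globally generated line bundle over a compact
complex manifold $M$ of dimension $m>k$. Suppose that $N\ge10^{27}k^7$ and
$k(N+1)\ge2m-1$. Then there is a nonempty open set of $k$-tuples in
$H^0(M,L^N)^k$ whose simultaneous zero sets are hyperbolic submanifolds of
codimension $k$.
\end{cor}

\begin{proof}
A general choice of $m+1$ sections of $L$ has no common zero and defines a map
$\pi:M\to\CP^m$ with $\pi^*\ocal(1)=L$. This map is finite because $L$ is
positive. By Bertini's theorem and Theorem \ref{main}, we can choose
$P\in\scal$ so that $\pi^*P$ vanishes transversally and $Z_P$ is hyperbolic.
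An entire curve in $\pi^{-1}(Z_P)$ would project to an entire curve in $Z_P$,
so $\pi^{-1}(Z_P)$ is hyperbolic. Transversality and hyperbolicity persist
under small perturbations of $\pi^*P$ in $H^0(M,L^N)^k$.
\end{proof}

\end{document}
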